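\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\def\R{\mathbb{R}}
\def\Hess{\operatorname{Hess}}
\def\supp{\operatorname{supp}}
\def\inte{\operatorname{int}}

\begin{document}
\title[Differentiable convex functions in nonnegative curvature]{A nonnegatively curved manifold on which every differentiable convex function is constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In nonpositive curvature, the Moreau--Yosida envelope turns convex functions into convex functions of class $C^1$. We show that no procedure can do this in nonnegative curvature. For every $n\geq4$ we construct a complete smooth metric of nonnegative sectional curvature on $\R^n$ whose only differentiable convex functions are the constants. Thus the convex exhaustion function of Cheeger and Gromoll cannot be made to gain even one derivative, and the smoothing problem of Greene and Wu has a negative answer in every differentiability class.
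\end{abstract}

\maketitle

\section{Introduction}

A real function on a Riemannian manifold is convex if its restriction to every geodesic is convex. Cheeger and Gromoll \cite{cg} proved that each complete noncompact manifold of nonnegative sectional curvature carries a convex exhaustion function, that is, a convex function with compact sublevel sets. Their function is Lipschitz and usually not differentiable. Greene and Wu \cite{gw76} showed that in positive curvature it can be replaced by a smooth one. Their method needs strict convexity, and it leaves open whether convex functions can be regularized without this assumption; see \cite[Section 1]{af}.

The lack of regularity has to be dealt with throughout the subject. Greene's survey \cite{greene} develops the theory by means of nonsmooth calculus, and Cabezas-Rivas and Wilking \cite{cw} have to work around the corners of the Cheeger--Gromoll sublevel sets when they construct a Ricci flow. The least one could hope for is a convex exhaustion with a continuous gradient. In nonpositive curvature, first order regularization is indeed available \cite{af}.

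\emph{We prove that in nonnegative curvature even this fails: a complete metric on $\R^n$ can force every nonconstant convex function to have a corner.}

An obstruction to $C^1$ regularity cannot be read off from a Hessian or a Jacobi equation. It has to prescribe two different limiting directions for the gradient at one point. Moreover, the metric that does this must be smooth and must keep the sign of its curvature. We obtain the two directions at the focus of a lens that makes a whole pencil of geodesics parallel. The directions are then imposed on all convex functions by a sequence of closed geodesics.

\subsection{Smoothing of convex functions}
On $\R^n$, and hence on every complete flat manifold, convolution with a radial kernel approximates a convex function locally uniformly by smooth convex functions. Azagra \cite{azagra} proved that on $\R^n$ the approximation can even be made uniform. On a curved manifold convolution produces a small error in the Hessian, and Greene and Wu \cite{gw76,gw79} use strict convexity to absorb it.

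The closest negative result that we know of is due to Smith \cite{smith}. For each $k$ he found a flat manifold with a $C^k$ convex function that has no global approximation by $C^{k+1}$ convex functions; see also \cite[Section 1]{azagra}. By the first observation above, flat examples cannot decide the problem of approximation on compact subsets of a complete manifold. Nor can they decide whether a regular convex exhaustion exists.

\subsection{Nonnegative curvature}
The usual constructions do not suggest that anything goes wrong.

\begin{exa}[Convex graphs]
The graph of a smooth proper convex function $\R^n\to[0,\infty)$ has nonnegative curvature. The last coordinate is a smooth convex exhaustion of it.
\end{exa}

\begin{exa}[Products]
If $N$ is closed, a convex function on $N\times\R^k$ depends only on the second variable, so it can be smoothed by convolution.
\end{exa}

Our manifold is also a convex hypersurface. It lies in the product of a Euclidean space with a nonnegatively curved plane.

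\subsection{Envelopes and gradient flows}
The Moreau--Yosida envelope of a convex function $f$ is
$$f_\lambda(x)=\inf_y\Big[f(y)+\frac1{2\lambda}d(x,y)^2\Big],\qquad\lambda>0.$$
Azagra and Ferrera \cite{af} proved that on a complete manifold of nonpositive curvature, $f_\lambda$ is convex and $C^1$ on any given bounded open convex set once $\lambda$ is small, and converges there uniformly to $f$. They also showed that this particular construction breaks down in positive curvature. This leaves the question whether another construction can take its place.

One feature of the theory does not depend on curvature: gradient descent for a convex function moves closer to every point where the function is smaller. This Fej\'er monotonicity underlies the convergence theorems of Mayer \cite{mayer} and Ba\v{c}\'ak \cite{bacak} for gradient flows and proximal sequences. We use it to pass from one curve to the whole manifold.

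\subsection{Main results}
All manifolds and metrics below are of class $C^\infty$.

\begin{thm}\label{thm:main}
For every $n\geq4$ there is a complete Riemannian manifold $M$, diffeomorphic to $\R^n$ and of nonnegative sectional curvature, on which every differentiable convex function is constant. In particular, $M$ has no differentiable convex exhaustion function.
\end{thm}

Regularization fails on $M$ even if the approximating functions need only be defined near a compact set.

\begin{thm}\label{thm:local}
Let $f$ be any convex exhaustion function of the manifold $M$ of Theorem~\ref{thm:main}, for instance that of Cheeger and Gromoll. There are a compact set $N\subset M$ and a number $\varepsilon>0$ such that
$$\sup_N|f-g|\geq\varepsilon$$
for every differentiable convex function $g$ defined on a neighborhood of $N$.
\end{thm}

Both theorems are proved in Section~\ref{sec:proofs}. Two comments on their scope are in order.

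\begin{rem}[Curvature]
By \cite{gw76}, the curvature in Theorem~\ref{thm:main} cannot be positive everywhere. In our example all sectional curvatures are positive on a nonempty open set.
\end{rem}

\begin{rem}[Dimension]
The construction uses two dimensions for the lenses and a sphere of dimension $n-2\geq2$ to hold infinitely many great circles. It says nothing about dimension three.
\end{rem}

\section{Preliminaries}

A function on an open subset of a Riemannian manifold is called convex if it is convex along each geodesic segment in that subset. This is a local property. Differentiable convex functions are of class $C^1$ \cite[Section 3]{af}, and they satisfy
\begin{equation}\label{eq:subgrad}
g(\exp_pv)\geq g(p)+\langle\nabla g(p),v\rangle
\end{equation}
whenever the geodesic from $p$ with velocity $v$ stays in the domain up to time $1$.

We fix a smooth function $h:\R\to[0,\infty)$ with $h=0$ on $(-\infty,0]$, $h''>0$ on $(0,\infty)$ and $h(1)=1$. Note that $h(s)\leq sh'(s)$.

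\subsection{Closed curves}
Convex functions are constant on closed geodesics. We need a version of this fact for other closed curves.

\begin{prop}\label{prop:loop}
Let $g$ be a $C^1$ convex function and $c$ a smooth $2\pi$-periodic curve in its domain. Write $Dc'$ for the covariant acceleration of $c$. Then
$$\int_0^{2\pi}\langle\nabla g(c(t)),Dc'(t)\rangle\,dt\leq0.$$
\end{prop}
\begin{proof}
Uniformly in $t$ we have $\exp_{c(t)}^{-1}c(t\pm s)=\pm sc'(t)+\frac{s^2}2Dc'(t)+O(s^3)$. By \eqref{eq:subgrad},
$$g(c(t+s))+g(c(t-s))-2g(c(t))\geq s^2\langle\nabla g(c(t)),Dc'(t)\rangle+O(s^3).$$
The left side has integral zero over a period. Divide by $s^2$ and let $s\downarrow0$.
\end{proof}

\subsection{Gluing}
Call a function on an open set \emph{admissible} if it is smooth, bounded and convex. Sums of admissible functions are admissible, and so is $h(\psi-\mathrm{const})$ for admissible $\psi$. The next statement uses the familiar smooth maximum, as in \cite[Section 2]{azagra}.

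\begin{prop}\label{prop:glue}
Let $U\subset U'$ be open sets, $p\in U$, and let $\psi$ be admissible on $U$. Suppose that some admissible function $D$ on $U'$ satisfies $D(p)=0$ and $D\geq\delta>0$ on $U'\cap\partial U$. Then there is an admissible function on $U'$ that equals $\psi$ near $p$.
\end{prop}
\begin{proof}
Take a smooth convex $\zeta$ with $\zeta(s)=0$ for $s\leq-1$ and $\zeta(s)=s$ for $s\geq1$. The function $(s,t)\mapsto t+\zeta(s-t)$ is convex and nondecreasing in each variable. Put $E=C(D-\delta/2)$, where $C\delta/2>1+\sup|\psi|$. Then $E+\zeta(\psi-E)$ is admissible on $U$. It equals $\psi$ near $p$, and it equals $E$ near $U'\cap\partial U$. Extend it by $E$.
\end{proof}

\subsection{Fej\'er monotone curves}
The proof below rests on the continuous form of the estimate used for proximal sequences in \cite[Section 3]{bacak}; compare \cite{mayer}.

\begin{prop}\label{prop:fejer}
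Let $g$ be a $C^1$ convex function on a complete connected Riemannian manifold. Suppose there are numbers $c$ and $\Delta$ such that every point lies within distance $\Delta$ of the set $\{g\leq c\}$. Then $g$ is constant.
\end{prop}
\begin{proof}
Assume that $g(q)=c+\delta$ with $\delta>0$. By Peano's theorem there is a maximal solution $x:[0,T)\to M$ of $x'=\nabla g(x)$ with $x(0)=q$. Along it $g\geq c+\delta$. Fix $S<T$ and choose $y$ with $g(y)\leq c$ and $d(x(S),y)\leq\Delta$.

Consider the descending curve $\bar x(s)=x(S-s)$. Let $v$ be the initial velocity of a minimal geodesic from $\bar x(s)$ to $y$, parametrized by $[0,1]$. By the first variation formula and \eqref{eq:subgrad}, the upper right derivative of $\frac12d(\bar x(s),y)^2$ is at most
$$\langle\nabla g(\bar x(s)),v\rangle\leq g(y)-g(\bar x(s))\leq-\delta.$$
Therefore $d(q,y)^2\leq\Delta^2-2\delta S$. It follows that $T<\infty$, and that $d(q,x(S))\leq2\Delta$ for all $S<T$. But a solution that stays in a compact set can be continued, a contradiction.

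Hence $g\leq c$ everywhere. A convex function on $\R$ that is bounded above is constant, so $g$ is constant on every geodesic.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

We first construct a nonnegatively curved plane $B$ and a supply of admissible functions on a strip in it. These functions are then built into the equation of $M$.

\subsection{A plane with infinitely many lenses}
Fix a smooth convex function $\omega:\R\to[0,\infty)$ with $\omega(r)=1-r/2$ for $r\leq1$ and $\omega(r)=0$ for $r\geq3$. Fix also a smooth even function $\kappa:\R\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$. Put $k=2\sup\omega''$, choose $\mu\in(0,\frac1{100})$ with $20\mu<\pi/(2\sqrt k)$, and set
$$\delta_j=10^{-j}\mu,\qquad\theta_j=100^{-j}\delta_j,\qquad\kappa_j(y)=\kappa(y/\theta_j),\qquad j\geq1.$$

We describe the $j$-th piece in a Euclidean plane of its own, and omit the index $j$ from some of the notation. Let
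\begin{gather*}
\alpha(y)=\frac12\int_0^y\kappa_j,\qquad\nu=(\sin\alpha,\cos\alpha),\qquad\tau=(\cos\alpha,-\sin\alpha),\\
b(y)=\int_0^y(1-\kappa_j)\tau,\qquad\Psi(r,y)=b(y)+r\nu(y).
\end{gather*}
The curve $b$ bounds a closed convex subset $Q$ of the lower half-plane, with outer normals $\nu(y)$. It has a corner at the origin, because $b(y)=0$ for $|y|\leq\theta_j/2$. We call this corner $x_j$. The map $\Psi$ gives coordinates $r>0$, $y\in\R$ on the complement of $Q$. Here $r$ is the distance to $Q$, and the Euclidean metric is $dr^2+J_0^2dy^2$ with $J_0=1-\kappa_j(y)(1-r/2)$.

Replace this metric by
\begin{equation}\label{eq:lens}
dr^2+J^2dy^2,\qquad J=1-\kappa_j(y)\,\omega(r).
\end{equation}
The two metrics agree outside the set $\Lambda_j=\{r\geq1,\ |y|\leq\theta_j\}$, which we call the \emph{lens}. We have $0<J\leq\min\{1,J_0\}$, with $J\geq\frac12$ on the lens and $J=1$ for $r\geq3$. The Gauss curvature $K=\kappa_j\omega''/J$ lies in $[0,k]$. Its integral is $2\beta_j$, where $\beta_j=\alpha(\theta_j)\in[\theta_j/4,\theta_j/2]$.

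The straight lines $r\mapsto\Psi(r,\pm\delta_j)$, $r\in\R$, meet at a point $(0,-H_j)$. They bound a closed sector $V_j$ with this apex and with angle $2\beta_j$, whose interior contains $x_j$ and the lens. The Euclidean distance from $x_j$ to either edge is
\begin{equation}\label{eq:width}
H_j\sin\beta_j=\int_0^{\delta_j}(1-\kappa_j)\cos(\beta_j-\alpha)\,dy\in[\delta_j-\theta_j,\delta_j].
\end{equation}
In particular $100^j\leq H_j\leq5\cdot100^j$.

Now move the sectors $V_1,V_2,\dots$ by rigid motions into one plane, side by side from left to right, with their apexes at the origin $O$. Write $E_{j-1}$ and $E_j$ for the edges of $V_j$. The closure $F$ of their union is a sector of angle $\sum2\beta_j<\frac1{100}$, with edges $E_0$ and $E_\infty$. We place it symmetrically about the upper vertical axis. Let $\varrho$ be the Euclidean distance from $O$. Then $\varrho(x_j)=H_j$, and $|\varrho-r-H_j|\leq1$ on $V_j\setminus Q$. So the lenses form a locally finite family of closed sets, and they lie at height more than $50$ above $O$.

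Let $B$ be this plane with the metric \eqref{eq:lens} on each lens and the Euclidean metric elsewhere. The metric is smooth and is nowhere larger than the Euclidean one. We write $d$ for its distance. On a lens,
$$|\partial_r\varrho|\leq1,\qquad|\partial_y\varrho|\leq\frac{J_0}\varrho\big(|b|+H_j\sin\beta_j\big)\leq2\delta_j\leq J.$$
Thus the proper function $\varrho$ is $2$-Lipschitz on $B$, and $B$ is complete.

Although $F$ is a sector, it is a narrow strip in the metric of $B$. Indeed, two points on opposite edges of $V_j$ with the same value of $\varrho$ are of the form $\Psi(r,\pm\delta_j)$. They are at distance at most $2\delta_j$: use a coordinate curve if $r>0$ and a chord otherwise. Similarly, every point of $V_j$ is within $\delta_j$ of an edge. With $s_j=\sum_{i<j}2\delta_i$ we obtain
\begin{equation}\label{eq:upper}
d(\cdot,E_0)\leq s_j\ \text{ on }E_{j-1},\qquad d(\cdot,E_\infty)\leq\tfrac29\delta_j\ \text{ on }E_j.
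\end{equation}
Also, every point of $F$ is within $\mu$ of both $E_0$ and $E_\infty$.

Let $L_1\supset E_0$ and $L_2\supset E_\infty$ be the full straight lines, and let $L_3$ be the horizontal axis. Let $\ell_1,\ell_2,\ell_3$ be the Euclidean signed distances to these lines, negative inside $F$. The half-planes $\{\ell_m\geq0\}$ miss all lenses, so the $L_m$ are geodesics of $B$. Put
$$W=\{\ell_1<2\mu,\ \ell_2<2\mu,\ \ell_3<2\mu\}.$$
Each point of $W$ is within Euclidean distance $3\mu$ of $F$. Hence it is within $d$-distance $4\mu$ of both $L_1$ and $L_2$.

\begin{lem}\label{lem:sides}
For $m=1,2$, let $f_m$ be the signed distance to $L_m$ in $B$, negative inside $F$. Then $f_m$ is admissible on $W$, and
\begin{equation}\label{eq:lower}
f_1(x_j)\leq-s_j-(\delta_j-\theta_j),\qquad f_2(x_j)\leq-(\delta_j-\theta_j).
\end{equation}
\end{lem}
\begin{proof}
The total curvature of $B$ is less than $\pi$. By the Gauss--Bonnet theorem there are no simple geodesic loops. Since $K\leq k$, Klingenberg's lemma shows that the injectivity radius is at least $\pi/\sqrt k$. Consequently $d(p,\cdot)^2$ is smooth with positive definite Hessian on the closed ball of radius $20\mu$ about any point $p$.

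Let $p\in W$, and let $q,q'$ be points of $L_m$ nearest to $p$, so that $d(q,q')\leq8\mu$. If they lie on the same side of $O$, the arc of $L_m$ between them has length $|\varrho(q)-\varrho(q')|\leq16\mu$. If not, one of them lies in the lower half-plane, far from the lenses, and the arc has length $d(q,q')$. In both cases the arc lies within $20\mu$ of $p$. Hence $q=q'$, and this point is a nondegenerate minimum of $d(p,\cdot)^2$ on $L_m$. So $f_m$ is smooth on $W$, and $|f_m|\leq4\mu$ there.

On the flat side of $L_m$ we have $f_m=\ell_m$. On the other side use Fermi coordinates along the minimal segment from $L_m$ to $p$. The metric is $ds^2+A^2dt^2$ with $s=-f_m$. Here $A_s=0$ on $L_m$ and $A_{ss}=-KA\leq0$. Thus $\Hess s=AA_s\,dt^2\leq0$, and $f_m$ is convex.

The ball of radius $\delta_j$ about $x_j$ is Euclidean. By \eqref{eq:width}, a curve from $x_j$ needs length at least $\delta_j-\theta_j$ to leave $V_j$. This gives the bound on $f_2$. A shortest curve from $x_j$ to $L_1$ has length at most $\mu$, so it stays in the upper half-plane and in $\{\varrho\geq H_j-1\}$. It must also cross $V_{j-1},\dots,V_1$. In this region each $V_i$ with $i<j$ has $r\geq3$, and is therefore a flat strip of width $2\delta_i$. This gives the bound on $f_1$.
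\end{proof}

For $|y|\leq\theta_j/2$, the curves $r\mapsto\Psi(r,y)$ all issue from $x_j$, in different directions. The next lemma shows that the normals to each of them can be approximated by gradients of admissible functions, arbitrarily close to $x_j$.

\begin{lem}\label{lem:sweep}
Fix $j$. Let $p=\Psi(r_0,y_0)$, where $|y_0|\leq\theta_j/2$ and $r_0>0$ is sufficiently small. Then each of the vectors $\pm\tau(y_0)$ is a limit of vectors $\nabla\psi(p)/|\nabla\psi(p)|$ with $\psi$ admissible on $W$.
\end{lem}
\begin{proof}
Let $t=\langle\,\cdot-x_j,\nu(0)\rangle$ be the Euclidean height above $x_j$ along the axis of $V_j$. Choose $\varepsilon\in(0,\frac14)$ with $2\varepsilon<t(p)$, and put $U=\inte V_j\cap\{t>\varepsilon\}$. Since $Q\subset\{t\leq0\}$, we have $r>\varepsilon$ on $U$.

We first find suitable functions on $U$. On $\{r\geq\varepsilon,\ |y|\leq\delta_j\}$ define, for small $\eta>0$,
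$$m(r,y)=\int_\varepsilon^r\frac{e^{-s}}{J(s,y)^2}\,ds,\qquad u=y+\eta m.$$
In this region $\varepsilon/2\leq J\leq1$, and $J=1$ for $r\geq3$. Hence $m$, $m_y$, $m_{yy}$ and $J_y$ are bounded, while $m_r$, $m_{ry}$ and $J_r$ are $O(e^{-r})$. The implied constants, here and below, do not depend on $\eta$. For small $\eta$ we have $\frac12\leq u_y\leq2$. The components of the Hessian of $u$ are
$$u_{;rr}=\eta m_{rr},\qquad u_{;ry}=\eta m_{ry}-\frac{J_r}Ju_y,\qquad u_{;yy}=\eta m_{yy}+JJ_ru_r-\frac{J_y}Ju_y.$$
The vector $v=\partial_r-(u_r/u_y)\partial_y$ spans the kernel of $du$, and $u_r/u_y=O(\eta e^{-r})$. Using $m_{rr}+2(J_r/J)m_r=-e^{-r}J^{-2}$, we find for small $\eta$ that
\begin{gather*}
\Hess u(v,v)=-\eta e^{-r}J^{-2}+O(\eta^2e^{-2r})\leq-\tfrac12\eta e^{-r},\\
\Hess u(v,\partial_y)=O(e^{-r}),\qquad\Hess u(\partial_y,\partial_y)=O(1).
\end{gather*}
For $w=w_1v+w_2\partial_y$ and $\lambda>0$ this gives
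$$\lambda\,du(w)^2-\Hess u(w,w)\geq\tfrac12\eta e^{-r}w_1^2-Ce^{-r}|w_1w_2|+\big(\tfrac14\lambda-C\big)w_2^2.$$
The right side is nonnegative if $\lambda$ is large in terms of $\eta$. Then $e^{-\lambda u}$ is admissible on $U$. The direction of its gradient at $p$ tends to $-\tau(y_0)$ as $\eta\to0$. Since $J$ is even in $y$, the same computation with $u=-y+\eta m$ yields the direction $+\tau(y_0)$.

It remains to extend these functions to $W$ without changing them near $p$. The function $h(2\varepsilon-t)$ vanishes near the lens $\Lambda_j$, where $t>\frac12$, so it is admissible on $\inte V_j$. It vanishes at $p$ and equals $h(\varepsilon)$ on $\inte V_j\cap\partial U$. Proposition~\ref{prop:glue} therefore extends our functions to $\inte V_j$.

Next consider the admissible function
$$D=h\big(f_1-f_1(x_j)-\tfrac14\delta_j\big)+h\big(f_2-f_2(x_j)-\tfrac14\delta_j\big)$$
on $W$. It vanishes at $p$ if $r_0$ is small. By \eqref{eq:upper} and \eqref{eq:lower}, its first term is at least $h(\delta_j/2)$ on $E_{j-1}$, and its second term is at least $h(\delta_j/2)$ on $E_j$. A second application of Proposition~\ref{prop:glue} completes the proof.
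\end{proof}

\subsection{The hypersurface}
By Lemma~\ref{lem:sweep} we can choose a sequence of points $p_i\in\inte F$ and admissible functions $\psi_i$ on $W$, with $\nabla\psi_i(p_i)\neq0$, such that the unit vectors $Y_i=\nabla\psi_i(p_i)/|\nabla\psi_i(p_i)|$ have the following property.
\begin{quote}
$(*)$ For every $j$, and for each of the four vectors $Y=\pm\tau(\pm\theta_j/2)$ at $x_j$, some subsequence of $(p_i,Y_i)$ converges to $(x_j,Y)$.
\end{quote}
These four vectors come in two opposite pairs, and they span $T_{x_j}B$. Put $\xi_i=h(\psi_i-\psi_i(p_i))$.

Let $n\geq4$, and let $e_1,e_2,e_3$ be orthonormal vectors in $\R^{n-1}$. Set
$$a_i=\cos(1/i)\,e_1+\sin(1/i)\,e_2,\qquad a=e_1.$$
Let $\Pi_i$ be the plane spanned by $a_i$ and $e_3$, and $\Pi$ the plane spanned by $a$ and $e_3$. Choose smooth functions $\chi_i:\R^{n-1}\to[0,1]$ with $\chi_i(a_i)=1$. We require $\supp\chi_i$ to lie within $1/i$ of $a_i$ and to miss $\Pi$ and all $\Pi_l$ with $l\neq i$.

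The function $\Phi=\sum_{m=1}^3h(\ell_m/\mu)$ vanishes near the lenses. It is therefore convex both on $B$ and in the Euclidean sense. Its zero set is $F$, it has no critical points outside $F$, and $\{\Phi\leq1\}$ is a closed subset of $B$ contained in $W$. On $W\times\R^{n-1}$ define
$$G(x,z)=|z|^2+\Phi(x)+\sum_{i=1}^\infty\varepsilon_i\chi_i(z)^2\xi_i(x)^2,$$
where the numbers $\varepsilon_i>0$ are chosen as follows. Along a geodesic $(x(s),z(s))$ of the product we have $\xi_i\xi_i''\geq0$. Since $\xi_i$ is bounded, this gives
$$(\chi_i^2\xi_i^2)''\geq2(\chi_i\xi_i'+2\chi_i'\xi_i)^2+\big((\chi_i^2)''-8\chi_i'^2\big)\xi_i^2\geq-C_i|z'|^2$$
for some constant $C_i>0$. Take the $\varepsilon_i$ so small that $\sum\varepsilon_iC_i\leq1$ and that the series converges with all its derivatives on compact sets. Then $G$ is smooth, and
\begin{equation}\label{eq:hess}
\Hess G\geq\Hess\Phi+|dz|^2\geq0.
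\end{equation}
We define $M=\{G=1\}$, with the induced metric. Note that $M$ contains $F\times\{a\}$ and the circles
$$\Gamma_j=\{(x_j,z):z\in\Pi,\ |z|=1\}.$$

\begin{lem}\label{lem:manifold}
The set $M$ is a complete manifold of nonnegative sectional curvature, diffeomorphic to $\R^n$. Every point of $M$ can be joined to $F\times\{a\}$ by a curve in $M$ of length at most $5$.
\end{lem}
\begin{proof}
The function $G(x,\cdot)$ is strictly convex, and its only critical point is $z=0$. At a point $(x,0)\in M$ we have $\Phi(x)=1$, hence $d\Phi\neq0$. So $M$ is a smooth hypersurface, of dimension $n$. It is closed in $B\times\R^{n-1}$, and therefore complete.

Let $(x,z)\in M$. The fiber of $M$ over $x$ is a point or the boundary of a convex body in the unit ball. The nearest point projection maps the unit sphere onto the fiber and is $1$-Lipschitz. We can thus move within the fiber, by at most $\pi$, to the point $(x,\sqrt{1-\Phi(x)}\,a)$. Next move $x$ along a straight segment to the nearest point of $F$ in the Euclidean sense. The function $\Phi$ is monotone on this segment. Hence the corresponding curve $(x,\sqrt{1-\Phi(x)}\,a)$ in $M$ has length at most $3\mu+1$. This proves the last claim, and shows that $M$ is connected.

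By \eqref{eq:hess} the second fundamental form of $M$ is semidefinite. The ambient curvature is nonnegative, so the Gauss equation shows that the curvature of $M$ is nonnegative too. At points of $M$ where $\ell_1>0$ and $\ell_3>0$, the form $\Hess G$ is positive definite, and all sectional curvatures are positive. Finally, $M$ is noncompact. By Perelman's theorem \cite{perelman}, a complete connected noncompact manifold of nonnegative curvature, with all sectional curvatures positive at one point, is diffeomorphic to Euclidean space.
\end{proof}

\begin{lem}\label{lem:pin}
Let $g$ be a differentiable convex function on a neighborhood of $\Gamma_j$ in $M$. Then $\nabla g(x_j,a)$ is orthogonal to $T_{x_j}B\times\{0\}$.
\end{lem}
\begin{proof}
Let $Y$ be one of the four vectors in $(*)$, and consider large indices $i$ in the corresponding subsequence. Put $z_0(t)=\cos t\,a_i+\sin t\,e_3$. The circle $t\mapsto(p_i,z_0(t))$ lies in $M$ and is close to $\Gamma_j$, so it lies in the domain of $g$.

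Keep $i$ fixed for the moment, and write $\varphi=\varepsilon_i\xi_i^2$. Let $x$ tend to $p_i$ along the geodesic that leaves $p_i$ in the direction $Y_i$. Put $\sigma=\varphi(x)$ and $w=|\nabla\varphi(x)|$; both are positive and tend to zero. Since $h(s)\leq sh'(s)$, we have
\begin{equation}\label{eq:small}
\sigma=o(w),\qquad\nabla\varphi(x)/w\to Y_i.
\end{equation}

Near $x$ the function $\Phi$ vanishes. On $\Pi_i$ all terms of the series except the $i$-th vanish, together with their derivatives. Thus $M\cap(\{x\}\times\Pi_i)$ is given by the equation $|z|^2+\sigma\chi_i(z)^2=1$. By the implicit function theorem it is a closed curve $c(t)=(x,z(t))$, with $z=z_0+O(\sigma)$ in the $C^2$ norm. Along this curve, the ambient acceleration and the ambient gradient of $G$ are
$$c''=(0,-z_0)+O(\sigma),\qquad\nabla G=\big(\chi_i(z_0)^2\nabla\varphi(x),\,2z_0\big)+O(\sigma).$$
So $\langle c'',\nabla G\rangle=-2+O(\sigma)$ and $|\nabla G|^2=4+O(\sigma+w^2)$. The covariant acceleration of $c$ in $M$ is therefore
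$$Dc'=c''-\frac{\langle c'',\nabla G\rangle}{|\nabla G|^2}\nabla G=\Big(\tfrac12\chi_i(z_0)^2\nabla\varphi(x),\,0\Big)+O(\sigma+w^2).$$
Apply Proposition~\ref{prop:loop} to $c$, divide by $w$ and let $x\to p_i$. By \eqref{eq:small} and the continuity of $\nabla g$,
$$\int_0^{2\pi}\chi_i(z_0(t))^2\,\big\langle\nabla g(p_i,z_0(t)),(Y_i,0)\big\rangle\,dt\leq0.$$
Hence there is a unit vector $z_i\in\supp\chi_i$ with $\langle\nabla g(p_i,z_i),(Y_i,0)\rangle\leq0$.

Now let $i\to\infty$ along the subsequence. Then $(p_i,z_i)\to(x_j,a)$, and we obtain $\langle\nabla g(x_j,a),(Y,0)\rangle\leq0$. This holds for all four vectors $Y$, which proves the lemma.
\end{proof}

We can now deduce the two theorems. A geodesic of $B$ that passes from $F$ into a half-plane $\{\ell_m>0\}$ continues there as a straight line and never returns. So every geodesic segment of $B$ with endpoints in $F$ lies in $F$. For such a segment $\gamma$, the curve $(\gamma,a)$ is a geodesic of $B\times\R^{n-1}$ contained in $M$, and hence a geodesic of $M$.

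Let $\gamma_j$ be a minimal geodesic of $B$ from $x_j$ to $x_{j+1}$, and put
$$N_j=\Gamma_j\cup(\gamma_j\times\{a\})\cup\Gamma_{j+1}.$$
Suppose that $g$ is differentiable and convex near $N_j$. By Lemma~\ref{lem:pin}, its restriction to the geodesic $(\gamma_j,a)$ has derivative zero at both endpoints. This restriction is convex, so
\begin{equation}\label{eq:const}
g\ \text{ is constant on }\gamma_j\times\{a\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of Lemma~\ref{lem:manifold}, it remains to show that a differentiable convex function $g$ on $M$ is constant. By \eqref{eq:const}, $g$ takes a single value on the set $Z=\bigcup_j\gamma_j\times\{a\}$.

The function $\varrho$ takes every value in $[H_1,\infty)$ on $\bigcup_j\gamma_j$. Two points of $F$ with the same value of $\varrho$ are at distance at most $6\mu$, because each is within $\mu$ of $E_0$ and $\varrho$ is $2$-Lipschitz. The part of $F$ where $\varrho\leq H_1$ is compact. Hence all points of $F\times\{a\}$ lie within a fixed distance of $Z$ in $M$. By Lemma~\ref{lem:manifold}, the same holds for all points of $M$. Proposition~\ref{prop:fejer} now shows that $g$ is constant.
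\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The points $(x_j,a)$ leave every compact subset of $M$, so $f(x_j,a)\to\infty$. Choose $j$ such that
$$2\varepsilon:=f(x_{j+1},a)-f(x_j,a)>0,$$
and let $N=N_j$. By \eqref{eq:const}, a differentiable convex function $g$ defined near $N$ takes the same value at $(x_j,a)$ and $(x_{j+1},a)$. Therefore $|f-g|\geq\varepsilon$ at one of these two points.
\end{proof}

\begin{thebibliography}{11}

\bibitem{azagra} D.~Azagra, \emph{Global and fine approximation of convex functions}, Proc. Lond. Math. Soc. (3) 107 (2013), 799--824.

\bibitem{af} D.~Azagra and J.~Ferrera, \emph{Inf-convolution and regularization of convex functions on Riemannian manifolds of nonpositive curvature}, Rev. Mat. Complut. 19 (2006), 323--345; arXiv:math/0505496.

\bibitem{bacak} M.~Ba\v{c}\'ak, \emph{The proximal point algorithm in metric spaces}, Israel J. Math. 194 (2013), 689--701.

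\bibitem{cw} E.~Cabezas-Rivas and B.~Wilking, \emph{How to produce a Ricci flow via Cheeger--Gromoll exhaustion}, J. Eur. Math. Soc. 17 (2015), 3153--3194.

\bibitem{cg} J.~Cheeger and D.~Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. (2) 96 (1972), 413--443.

\bibitem{greene} R.~E. Greene, \emph{A genealogy of noncompact manifolds of nonnegative curvature: history and logic}, in Comparison Geometry, MSRI Publ. 30, Cambridge Univ. Press, 1997, 99--134.

\bibitem{gw76} R.~E. Greene and H.~Wu, \emph{$C^\infty$ convex functions and manifolds of positive curvature}, Acta Math. 137 (1976), 209--245.

\bibitem{gw79} R.~E. Greene and H.~Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. (4) 12 (1979), 47--84.

\bibitem{mayer} U.~F. Mayer, \emph{Gradient flows on nonpositively curved metric spaces and harmonic maps}, Comm. Anal. Geom. 6 (1998), 199--253.

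\bibitem{perelman} G.~Perelman, \emph{Proof of the soul conjecture of Cheeger and Gromoll}, J. Differential Geom. 40 (1994), 209--212.

\bibitem{smith} P.~A.~N. Smith, \emph{Counterexamples to smoothing convex functions}, Canad. Math. Bull. 29 (1986), 308--313.

\end{thebibliography}

\end{document}
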